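\documentclass[10pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}
\newcommand{\GG}{\mathcal G}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\Wt}{\widetilde W}
\newcommand{\la}{\lambda}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\jb}[1]{\langle#1\rangle}
\DeclareMathOperator{\sgn}{sgn}

\title{\textbf{Stable type II shock formation for the 1d fractal Burgers equation}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $3/10\le\alpha<1/2$ we describe the first singularity of
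\[
\partial_tu+u\partial_xu+(-\Delta)^\alpha u=0
\]
for an open set of data in $H^6(\R)$. The solution concentrates a smooth steady state at a single point, and its gradient grows like an explicit power of $(T_*-t)^{-1}$, faster than the self-similar rate. The scale-invariant norm $C^{1-2\alpha}$ stays bounded, and the solution ends in a cusp of exponent $1-2\alpha$ whose coefficient depends only on $\alpha$. Stable singularities had been described only for $\alpha<1/3$. Our result covers the rest of the supercritical range and shows that two stable singularities coexist when $3/10\le\alpha<1/3$.
\end{abstract}

\tableofcontents

\section{Introduction}
We consider the Cauchy problem for the \emph{fractal Burgers equation}
\begin{equation}\label{eq:fb}
\partial_tu+u\partial_xu+(-\Delta)^\alpha u=0,\qquad u(x,0)=u_0(x),\qquad x\in\R .
\end{equation}
The operator $(-\Delta)^\alpha$ has symbol $|\xi|^{2\alpha}$. For a suitable constant $C_\alpha>0$,
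\begin{equation}\label{eq:sing}
(-\Delta)^\alpha f(x)=C_\alpha\int_\R\frac{f(x)-f(y)}{|x-y|^{1+2\alpha}}\,dy .
\end{equation}
Smooth solutions are global when $\alpha\ge1/2$. In the supercritical range $\alpha<1/2$ their gradient can become infinite in finite time. We ask what the singularity looks like when it is stable under perturbation of the data.

\subsection{Earlier Work on the Fractal Burgers Equation}
An early systematic study of \eqref{eq:fb} is due to Biler, Funaki and Woyczynski \cite{BFW}. Supercritical blowup was proved by Alibaud, Droniou and Vovelle \cite{ADV}, by Kiselev, Nazarov and Shterenberg \cite{KNS}, and by Dong, Du and Li \cite{DDL}. Miller \cite{Mil} recently gave another proof. These arguments do not identify the singularity.

Two works do. For $\alpha<1/3$, Chickering, Moreno-Vasquez and Pandya \cite{CMP} found an open set of $H^6$ data whose solutions approach the stable self-similar profile of the inviscid Burgers equation. The gradient grows like $(T_*-t)^{-1}$ and a $C^{1/3}$ cusp forms. Oh and Pasqualotto \cite{OP} obtained this regime independently. For every integer $n\ge2$ with $2\alpha<2n/(2n+1)$ they also constructed $C^{1/(2n+1)}$ cusps, from a set of data of codimension $2n-2$. In both papers the dissipation is asymptotically negligible. For recent stable cusps in other nonlocal transport equations, see \cite{KKS} and its references.

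When $\alpha\ge1/3$, the dissipation is not negligible on the stable Burgers profile. It is observed in \cite[Section 5.5]{CMP} that open sets of data still blow up in this range, and numerical evidence for a different profile is reported there. To our knowledge, no stable singularity has been described for any $\alpha\in[1/3,1/2)$.

\subsection{Steady States, Modulation, and Type II Singularities}
A singularity is of \emph{type II} if it forms faster than scaling predicts. Herrero and Vel\'azquez \cite{HV} found such singularities for the supercritical semilinear heat equation. In their scenario the solution approaches a singular steady state at the self-similar scale, and a smooth steady state at a much smaller scale. We show that the same scenario occurs for \eqref{eq:fb}.

The closest analogue that we know is boundary gradient blowup for the viscous Hamilton--Jacobi equation \cite{GH,PS,MS}, where the basic rate is obtained by controlling the time derivative with the maximum principle. We use this idea. We also use the idea of estimating powers of the linearized operator applied to the error, which comes from the energy method of \cite{RR,MRR}; see also \cite{Col,GIN}. The overall scheme of modulation and bootstrap follows \cite{BSV,CMP}.

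The steady equation for \eqref{eq:fb} is nonlocal, so the ODE and zero-number tools common in type II problems are unavailable. We construct the steady state by Perron's method. We estimate the linearized operator by a two-point maximum principle, in the spirit of Kiselev, Nazarov and Volberg \cite{KNV} and of monotone couplings of jump processes.

\subsection{Summary of the Result}
\begin{theorem}[Informal statement]
Let $3/10\le\alpha<1/2$. There are explicit constants $c_*>0$ and $\beta\in(0,1-2\alpha)$, and a nonempty open set of data in $H^6(\R)$, with the following property. The solution of \eqref{eq:fb} becomes singular at a single point $(x_*,T_*)$, with
\[
\norm{\partial_xu(\cdot,t)}_{L^\infty}\asymp(T_*-t)^{-\frac{2\alpha}{1-2\alpha-\beta}},\qquad
u(x_*+x,T_*)-u(x_*,T_*)\sim-c_*\sgn(x)|x|^{1-2\alpha}\quad(x\to0).
\]
\end{theorem}

Theorem \ref{thm:main} and Corollary \ref{cor:open} give the precise statement. Together with \cite{CMP,OP}, they provide a stable singularity for every $0<\alpha<1/2$.

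A uniform bound in $C^s$ with $s>1-2\alpha$ prevents blowup; see \cite{Sil} and the discussion in \cite{OP}. Our solutions are bounded in $C^{1-2\alpha}$, so this criterion fails at the endpoint. The cusps of \cite{CMP,OP} all have exponent strictly below $1-2\alpha$.

\paragraph{Symmetry and Modulation.}
We use three parameters $\xi,\kappa,\la$, for translation, Galilean invariance, and the scaling $u\mapsto\la^{1-2\alpha}u(x/\la,t/\la^{2\alpha})$. The steady state is odd, but the data need not be. The odd part of the error drives $\la$ to zero, and we control it after one application of the linearized operator. The even part has two symmetry modes. We remove both by integrating once in space and applying the resulting operator twice.

\section{Modulated Transformation, Initial Data, and Statement of Theorem}
From now on $3/10\le\alpha<1/2$, and
\[
\gamma=2\alpha,\qquad\sigma=1-\gamma,\qquad\Lambda=(-\Delta)^\alpha,\qquad\jb x=(1+x^2)^{1/2}.
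\]
An odd function is specified by its values on $x>0$, and inequalities between odd functions refer to $x>0$. In particular, $x^q$ is extended oddly. We write $f_o$ and $f_e$ for the odd and even parts of $f$. We fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

We use the standard local theory given by the energy method (see \cite{KNS,DDL}). For $u_0\in H^6(\R)$ there is a unique maximal solution $u\in C([0,T_*);H^6)$. It belongs to $C^\infty((0,T_*);H^s)$ for every $s$, and its $L^2$ and $L^\infty$ norms do not increase. If $T_*<\infty$, then $\partial_xu$ is unbounded on $\R\times[0,T_*)$.

\subsection{The Steady States}
For $-2<q<1+\gamma$ we have the classical identity
\begin{equation}\label{eq:k}
\Lambda x^q=k(q)x^{q-\gamma},\qquad
k(q)=2^\gamma\frac{\Gamma(1+\frac q2)\,\Gamma(\frac{1+\gamma-q}2)}{\Gamma(\frac{1-q}2)\,\Gamma(1+\frac{q-\gamma}2)} .
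\end{equation}
Here $\Lambda$ acts on odd functions by \eqref{eq:odd}. The closed form of $k$ is not needed in the proofs. Put
\[
c_*=\frac{k(\sigma)}\sigma,\qquad S(x)=c_*x^\sigma,\qquad m(q)=c_*(q+\sigma)-k(q).
\]
Then $SS'=\Lambda S$, so $-S$ is a singular steady state of \eqref{eq:fb}. The linearization at $S$ acts on powers by $(Sx^q)'-\Lambda x^q=m(q)x^{q-\gamma}$. By Lemma \ref{lem:k}, $m$ has exactly one zero $\beta$ in $(0,\sigma)$, and $\beta<2\gamma-1$. We set $\delta=\sigma-\beta$ and fix any $p$ with
\begin{equation}\label{eq:p}
\max\Big\{\frac{1+\beta}2,\ 2\gamma-1\Big\}<p<\gamma .
\end{equation}
Note that $0<\delta<\sigma<1/2<p$. The next proposition is proved in Appendix \ref{app:Q}.

\begin{proposition}\label{prop:Q}
There is an odd function $Q\in C^\infty(\R)$ with $QQ'=\Lambda Q$ and the following properties.
\begin{enumerate}[label=(\alph*)]
\item $Q$ is increasing and concave on $[0,\infty)$, and $Q'(0)>0>Q'''(0)$.
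\item $|\partial_x^j(Q-S+x^\beta)|\le C_jx^{\beta-\delta-j}$ for all $x\ge1$ and $j\ge0$.
\item The function $\psi=xQ'-\sigma Q$ satisfies $\psi\asymp x\jb x^{\beta-1}$.
\end{enumerate}
\end{proposition}

For $\la>0$ let
\[
Q_\la=\la^\sigma Q(x/\la),\qquad\psi_\la=\la^\beta\psi(x/\la),\qquad r=(\la^2+x^2)^{1/2},\qquad
\norm f_{n,q}=\max_{0\le j\le n}\sup_{x\in\R}r^{j-q}|\partial_x^jf|.
\]
The proposition gives, uniformly in $\la$,
\begin{equation}\label{eq:Qb}
Q_\la\asymp xr^{-\gamma},\quad\psi_\la\asymp xr^{\beta-1},\quad
\norm{Q_\la}_{n,\sigma}+\norm{\psi_\la}_{n,\beta}\le C_n,\quad
|\la\partial_\la\psi_\la|\lesssim(\la/r)^\delta\psi_\la .
\end{equation}
We use two operators, whose dependence on $\la$ is suppressed:
\[
\LL f=(Q_\la f)_x-\Lambda f,\qquad\GG f=Q_\la f_x-\Lambda f .
\]
They satisfy
\begin{equation}\label{eq:ker}
\LL\psi_\la=0,\qquad\GG Q_\la=0,\qquad\GG x=Q_\la,\qquad\partial_x\GG=\LL\partial_x .
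\end{equation}
The first identity is the $\la$-derivative of the steady equation, because $\la\partial_\la Q_\la=-\la^\delta\psi_\la$.

\subsection{The Modulated Transformation}
Assume $u_0'(0)<0$. As long as $u_x(\xi(t),t)<0$, we define the modulation functions by
\[
\dot\xi=\kappa=u(\xi(t),t),\quad\xi(0)=0,\qquad
Q'(0)\la(t)^{-\gamma}=-u_x(\xi(t),t),\qquad a=-\la^{\delta-1}\dot\la .
\]
Then $\partial_tQ_\la=a\psi_\la$. We write $\la_0=\la(0)$ and
\[
W(x,t)=\kappa(t)-u(x+\xi(t),t),\qquad\Wt=W-Q_\la .
\]
By construction $\Wt(0,t)=\Wt_x(0,t)=0$. The localized error $w$ and the quantities derived from it are
\begin{equation}\label{eq:defs}
w=\int_0^x\chi\,\Wt_y\,dy,\qquad Y=\LL w_o,\qquad z=\int_0^xw_e\,dy,\qquad z_1=\GG z,\qquad Z=\GG z_1 .
\end{equation}
The function $w$ equals $\Wt$ on $[-1,1]$ and is constant on each side of $[-2,2]$. The other four functions are odd. Their evolution equations are in Appendix \ref{app:evol}.

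\subsection{Assumptions on the Initial Data}
For a constant $A\ge1$, we assume that at $t=0$
\begin{align}
|\partial_x^j\Wt|&\le A(r^{p-j}+1)&&(x\in\R,\ 1\le j\le5),\label{eq:D1}\\
A^{-1}\psi_{\la_0}-Ax\le Y&\le A\psi_{\la_0}+Ax&&(x>0).\label{eq:D2}
\end{align}
Near the origin, $Y$ is the leading term in the odd part of $\partial_tW$. So \eqref{eq:D2} says that the solution starts out moving along the family $Q_\la$ towards $S$.

\subsection{Main Theorem}
\begin{theorem}\label{thm:main}
Let $3/10\le\alpha<1/2$, let $p$ satisfy \eqref{eq:p}, and let $A\ge1$. There is $\la_*\in(0,1)$ with the following property. If $u_0\in H^6(\R)$ satisfies $u_0'(0)<0$, $\la_0\le\la_*$, \eqref{eq:D1} and \eqref{eq:D2}, then the solution of \eqref{eq:fb} blows up in finite time, and:
\begin{enumerate}[label=(\roman*)]
\item The blowup time satisfies $T_*\asymp\la_0^\delta$, and $\xi(t)$ tends to a point $x_*$ with $|x_*|\le\norm{u_0}_{L^\infty}T_*$.
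\item Outside any neighborhood of $x_*$, the solution stays bounded in $C^5$ as $t\to T_*$.
\item We have $\la(t)\asymp(T_*-t)^{1/\delta}$ and
\[
\norm{\partial_xu(\cdot,t)}_{L^\infty}\asymp-\partial_xu(\xi(t),t)\asymp(T_*-t)^{-\gamma/\delta}.
\]
\item As $t\to T_*$, $\ \la^{-\sigma}\big(u(\xi+\la y,t)-\kappa\big)\to-Q(y)$ in $C^5_{\rm loc}(\R)$.
\item At the self-similar scale $\rho=(T_*-t)^{1/\gamma}$, $\ \rho^{-\sigma}\big(u(\xi+\rho y,t)-\kappa\big)\to-S(y)$ locally uniformly.
\item The solution is bounded in $C^\sigma(\R)$ up to $T_*$, while $[u(\cdot,t)]_{C^{0,s}}\asymp(T_*-t)^{-(s-\sigma)/\delta}$ for $\sigma<s\le1$. It has a locally uniform limit at $T_*$, and
\[
u(x_*+x,T_*)=u(x_*,T_*)-c_*\sgn(x)|x|^{\sigma}+O(|x|^p)\qquad(|x|\le1).
\]
\end{enumerate}
\end{theorem}

The exponent in (iii) satisfies $\gamma/\delta>\gamma/\sigma\ge3/2$, so the blowup is of type II. At $\alpha=1/3$ one has $c_*=\Gamma(1/3)/\Gamma(2/3)$, and numerically $\beta\approx0.04$ and $\gamma/\delta\approx2.3$.

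\begin{corollary}\label{cor:open}
The conclusions of Theorem \ref{thm:main} hold on a nonempty open subset of $H^6(\R)$, which contains smooth compactly supported functions.
\end{corollary}

\section{Bootstraps: Assumptions and Consequences}
The constant $C$, and the constants in $\lesssim$ and $\asymp$, depend only on $\alpha,p,A$. The constant $C_M$ may also depend on the large bootstrap parameter $M$. No constant depends on $\la_0$ or on time. We choose $M$ first and $\la_*$ last.

\subsection{Bootstrap Assumptions}
We assume that on an interval $[0,t_1]\subset[0,T_*)$
\begin{gather}
(2A)^{-1}\le a\le2A,\label{eq:B1}\\
\norm w_{0,p}\le M,\label{eq:B2}\\
|\partial_x^j\Wt|\le M_1(r^{p-j}+1)\qquad(x\in\R,\ 1\le j\le5).\label{eq:B3}
\end{gather}
Here $M_1=C_1M$, where $C_1\ge1$ is independent of $M$ and is fixed in Lemma \ref{lem:top}.

\subsection{Consequences of the Bootstraps}
Since $\frac d{dt}\la^\delta=-\delta a$, the scale $\la$ decreases and
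\begin{equation}\label{eq:short}
t_1\le2A\la_0^\delta/\delta .
\end{equation}
Any quantity of the form $C_Mt_1$, or $C_M\la^s$ with $s>0$, is therefore as small as we wish once $\la_*$ is small.

On the support of $\chi$ we have $r\le3$. Hence \eqref{eq:B2}, \eqref{eq:B3} and Lemma \ref{lem:calc} give
\begin{equation}\label{eq:rough}
\norm w_{5,p}+\norm Y_{4,p-\gamma}+\norm z_{6,1+p}+\norm{z_1}_{5,1+p-\gamma}+\norm Z_{4,1+p-2\gamma}\lesssim M .
\end{equation}
At $t=0$ the left side is $\lesssim1$, by \eqref{eq:D1}. Define
\[
\eta=\tfrac12\min\{2p-1-\beta,\ p-\sigma,\ \delta\},\qquad\theta=(1+p-2\gamma)/\sigma .
\]
By \eqref{eq:p}, $\eta>0$ and $0<\theta<1$. Each of the numbers $s=2p-1-\beta$, $p-\sigma$, $\gamma-\delta$, $\gamma-\delta+\eta$ lies in $[2\eta,\gamma]$. For these $s$ and every $\epsilon>0$,
\begin{equation}\label{eq:absorb}
r^{s-\gamma}\le r^{2\eta-\gamma}+1\le\epsilon\min\{r^{\eta-\gamma},r^{-\gamma}\}+C_\epsilon .
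\end{equation}

\begin{lemma}[Forcing terms]\label{lem:force}
The forcing terms defined in Appendix \ref{app:evol} satisfy
\begin{gather*}
\norm E_{4,2p-1}\le C_M,\qquad|\partial_xF_1(0,t)|\le C_M\la^{2p-1-\gamma},\\
|F_Y|\le C_M\frac xr\big(r^{2p-1-\gamma}+r^{\beta+p-1}\big)\le C_M(r^{2\eta-\gamma}+1)\psi_\la,\qquad
|F_Z|\le C_M(r^{2\eta-\gamma}+1)Q_\la^\theta .
\end{gather*}
\end{lemma}

\begin{proof}
We bound the three terms of \eqref{eq:E} in the norm $\norm\cdot_{3,2p-2}$. The first is bounded by \eqref{eq:B3} and the product rule. In the second, $\Wt-w$ vanishes on $[-1,1]$ and its derivatives of orders $1$ to $5$ are bounded by $C_M$. That term is therefore bounded in $C^3$, and it is supported in $[-2,2]$. The third is supported in $|x|\ge1$. There we use \eqref{eq:Qb}, \eqref{eq:rough} and $p-\gamma<\beta<2p-1$. Since $E(0,t)=0$ and $2p-1>0$, integration gives the bound on $E$, and also $\norm H_{5,2p}\le C_M$.

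Now apply Lemma \ref{lem:calc}, noting that $2p<1+\gamma$. The function $\psi_\la z_x$ has zero derivative at the origin, so only $\GG H$ contributes to $\partial_xF_1(0,t)$. An odd function satisfies $|f|\lesssim(x/r)r^q\norm f_{1,q}$. This gives the first bound on $F_Y$, and
\[
|F_Z|\le C_M\frac xr\big(r^{2p-2\gamma}+r^{\beta+p-\gamma}\big)=C_M\big(r^{p-1}+r^{-\delta}\big)\frac xr\,r^{\theta\sigma}.
\]
We conclude with \eqref{eq:Qb}, \eqref{eq:absorb} and $(x/r)r^{\theta\sigma}\lesssim Q_\la^\theta$.
\end{proof}

\subsection{Closure of the Derivative Estimates}
At a large maximum of a derivative, the dissipation dominates the other terms. This is the mechanism behind the nonlinear maximum principle of Constantin and Vicol \cite{CV}.

\begin{lemma}\label{lem:top}
For a suitable $C_1$, if $M>2A$ and $\la_*$ is small, then \eqref{eq:B3} holds with $\frac34M_1$ in place of $M_1$.
\end{lemma}

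\begin{proof}
Fix $1\le j\le5$. Let $g=\partial_x^j\Wt$ and $B=\frac12M_1(r^{p-j}+1)+Lt$. The constant $L$ will depend on $M$, and by \eqref{eq:short} we may assume $Lt_1\le M_1/4$. It suffices to show $|g|<B$.

This holds at $t=0$. Also $g\to0$ as $|x|\to\infty$, uniformly on $[0,t_1]$. If the claim fails, there is thus a first contact point $(x,t)$ with $t>0$. The two signs are treated alike, so suppose $g=B$ there. Then $g_x=B_x$, and $g_t\ge B_t\ge L$ because $\la$ decreases.

Let $0<\nu\le1/4$ and $\ell=\nu\min\{r,1\}$, with $r$ evaluated at the contact point. Put $\omega(s)=C_\alpha(1-\chi(s/\ell))|s|^{-1-\gamma}$, so that $\int\omega=c_0\ell^{-\gamma}$ with $c_0=c_0(\alpha)>0$. In the remaining part of the kernel we use $g(x)-g(y)\ge B(x)-B(y)$. In the part $\omega$ we integrate by parts $j$ times. This gives
\[
\Lambda g(x)\ge c_0\ell^{-\gamma}B(x)-CM_1r^{p-j-1}\ell^{1-\gamma}-\Big|\int\omega^{(j)}(x-y)\Wt(y)\,dy\Big|,
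\]
where $|\omega^{(j)}(s)|\le C_\nu(\min\{r,1\}+|s|)^{-1-\gamma-j}$.

Suppose $r\le1/2$. We have $|\Wt(y)|\le M(r+|x-y|)^p$ for $|y|\le1$, and $|\Wt(y)|\le C_M|y|$ otherwise. The last integral is therefore at most $C_\nu(Mr^{p-j-\gamma}+C_M)$. We insert this into \eqref{eq:dj}, and use the bootstraps and $2p-1>\beta$:
\[
L\le g_t\le\big(CM_1+C_\nu M-\tfrac12c_0\nu^{-\gamma}M_1\big)r^{p-j-\gamma}+C_Mr^{\beta-j}+C_\nu C_M .
\]
Here $C$ does not depend on $\nu$ or $C_1$. Fix $\nu$ so that $\frac12c_0\nu^{-\gamma}\ge C+2$, and set $C_1=\max\{C_\nu,1\}$. The bracket is then at most $-1$. Since $\beta>p-\gamma$, the right side is bounded above by a constant $C_M$.

Suppose $r\ge1/2$. We have $\int\omega^{(j)}=0$ and $|\Wt(y)-\Wt(x)|\le C_M(1+|x-y|)$, so $\Lambda g(x)\ge-C_M$. Since $|W|+|\Wt|\le C_Mr$, the other terms on the right of \eqref{eq:dj} are also at most $C_M$.

In both cases $L\le C_M$, with a constant independent of $L$. Choosing $L$ larger gives a contradiction.
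\end{proof}

\section{Bootstraps: Closing the Weighted $L^\infty$ Estimates}
\subsection{The Modulation Variable}
Let $P=P_\eta^\la$ be the corrector of Lemma \ref{lem:corr}. By that lemma, \eqref{eq:Qb} and \eqref{eq:B1},
\[
|P|\lesssim r^\eta\psi_\la,\qquad\LL P\gtrsim r^{\eta-\gamma}\psi_\la,\qquad
|\partial_tP|\lesssim r^{\eta-\delta}\psi_\la,\qquad|\partial_t\psi_\la|\lesssim r^{-\delta}\psi_\la .
\]
Put $\mu=1/(10A)$. Since $r^{1-\beta}\psi_\la\asymp x$ and $0<\eta<1-\beta$, there is $A'\ge A$, independent of $M$, with $|P|\le\mu\psi_\la+(A'-A)x$. Define
\[
\Theta=(\mu+Lt)\psi_\la-P+A'(1+Lt)x\ \ge\ Ax .
\]
Again $L$ will depend on $M$, and we may assume $Lt_1\le\mu$. We have $\LL\psi_\la=0$ and $\LL x=(xQ_\la)_x\lesssim\psi_\la+x$. Hence
\[
(\partial_t-\LL)\Theta\ge C^{-1}r^{\eta-\gamma}\psi_\la+(L-C)(\psi_\la+x)-C(r^{2\eta-\gamma}+1)\psi_\la .
\]
By \eqref{eq:absorb} and Lemma \ref{lem:force}, the right side exceeds $|F_Y|+A|\partial_t\psi_\la|$ when $L$ is large.

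The functions $A\psi_\la+\Theta-Y$ and $Y-A^{-1}\psi_\la+\Theta$ are therefore supersolutions for $\partial_t-\LL$. They are nonnegative at $t=0$ by \eqref{eq:D2}. They are nonnegative for large $x$ because $Y$ and $\psi_\la$ are sublinear. Lemma \ref{lem:comp} gives
\begin{equation}\label{eq:Y2}
A^{-1}\psi_\la-\Theta\le Y\le A\psi_\la+\Theta .
\end{equation}
As $x\to0$, the ratio $\Theta/\psi_\la$ tends to $\mu+Lt+O(\la^\eta)\le3\mu$. By \eqref{eq:mod} and Lemma \ref{lem:force},
\begin{equation}\label{eq:a}
a=\frac{Y_x(0,t)}{\psi_\la'(0)}+O\big(C_M\la^{2p-1-\beta}\big).
\end{equation}
Thus $A^{-1}-4\mu\le a\le A+4\mu$, which strictly improves \eqref{eq:B1}.

\subsection{The Odd Part}
For $0<x\le1$, \eqref{eq:Y2} gives $|Y|\lesssim1\lesssim r^{p-\gamma}$. For $x\ge1$, equation \eqref{eq:Y}, together with \eqref{eq:rough} and Lemma \ref{lem:force}, gives $|Y_t|\le C_Mr^{p-\gamma}$. We integrate in time and use \eqref{eq:short}. It follows that $\norm Y_{0,p-\gamma}\lesssim1$.

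Interpolation with \eqref{eq:rough} gives $\norm Y_{3,p-\gamma}\lesssim M^{3/4}$. Since $\LL w_o=Y$ and $\partial_xw_o(0,t)=0$, Lemma \ref{lem:ell} yields
\begin{equation}\label{eq:wo}
\norm{w_o}_{0,p}\lesssim M^{3/4}.
\end{equation}

\subsection{The Even Part}
\paragraph{(The estimate for $Z$).}
By concavity, $Q_\la^\theta$ is touched from above at any $x_0>0$ by
\[
\theta Q_\la(x_0)^{\theta-1}Q_\la+(1-\theta)Q_\la(x_0)^\theta\sgn x .
\]
Hence \eqref{eq:touch} and \eqref{eq:ker} give $\GG Q_\la^\theta\le-(1-\theta)k(0)x^{-\gamma}Q_\la^\theta$. Also $\partial_tQ_\la\ge0$. For $A''\ge1$ we obtain
\[
(\partial_t-\GG)\big[(A''+Lt)Q_\la^\theta\big]\ge\big(L+(1-\theta)k(0)r^{-\gamma}\big)Q_\la^\theta\ge|F_Z|,
\]
where the last step holds for large $L=L(M)$, by \eqref{eq:absorb} and Lemma \ref{lem:force}.

At $t=0$ we have $\norm Z_{1,\theta\sigma}\lesssim1$, so $|Z|\le A''Q_\la^\theta$ with $A''$ independent of $M$. The function $z$ is affine for $x\ge2$, so Lemma \ref{lem:calc} gives $Z=O(x^{1-2\gamma})$ at infinity, uniformly on $[0,t_1]$. Lemma \ref{lem:comp} now gives $|Z|\le(A''+Lt)Q_\la^\theta$. With \eqref{eq:short}, and then by interpolation with \eqref{eq:rough},
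\begin{equation}\label{eq:Zb}
\norm Z_{0,1+p-2\gamma}\lesssim1,\qquad\norm Z_{3,1+p-2\gamma}\lesssim M^{3/4}.
\end{equation}

\paragraph{(The slope of $z_1$ at the origin).}
Let $d=\partial_xz_1(0,t)$. By \eqref{eq:mod}, \eqref{eq:Zb} and Lemma \ref{lem:force},
\[
|\dot d+Q'(0)\la^{-\gamma}d|\lesssim\big(M^{3/4}+C_M\la^{p-\sigma}\big)\la^{p-2\gamma}\lesssim M^{3/4}\la^{p-2\gamma}.
\]
The function $\la^{p-\gamma}$ increases in time, and $|d(0)|\lesssim\la_0^{p-\gamma}$. Comparison for this damped ODE gives
\begin{equation}\label{eq:db}
|d|\lesssim M^{3/4}\la^{p-\gamma}.
\end{equation}

\paragraph{(Recovering $w_e$).}
Apply Lemma \ref{lem:ell} to $\GG z_1=Z$ with $q=1+p-\gamma$. By \eqref{eq:Zb} and \eqref{eq:db}, $\norm{z_1}_{0,1+p-\gamma}\lesssim M^{3/4}$. Interpolation gives $\norm{z_1}_{3,1+p-\gamma}\lesssim M^{9/10}$.

Apply the lemma again, to $\GG z=z_1$ with $q=1+p$. Since $z_x(0,t)=0$, we get $\norm z_{0,1+p}\lesssim M^{9/10}$. One more interpolation gives
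\[
\norm{w_e}_{0,p}\le\norm z_{1,1+p}\lesssim M^{11/12}.
\]
Together with \eqref{eq:wo}, this shows $\norm w_{0,p}\le M/2$ for large $M$, which strictly improves \eqref{eq:B2}.

\section{Proof of Theorem}
\subsection{Finite Time Blowup}
Fix $M$ large and then $\la_*$ small. At $t=0$, the bounds \eqref{eq:B2} and \eqref{eq:B3} hold strictly, by \eqref{eq:D1}. The bound on $E_x(0,t)$ does not use \eqref{eq:B1}, so \eqref{eq:a} and \eqref{eq:D2} show that \eqref{eq:B1} holds strictly as well.

The quantities in the three bootstraps are continuous in time, and each bound has been strictly improved. The function $\la$ remains defined, because $u_x(\xi(t),t)\le u_0'(0)<0$ while $\la$ decreases. The bootstraps therefore hold on $[0,T_*)$, and $T_*<\infty$ by \eqref{eq:short}. From now on constants may depend on $M$.

By \eqref{eq:Qb} and \eqref{eq:B3},
\begin{equation}\label{eq:grad}
|W_x|\lesssim r^{-\gamma}+1,\qquad\text{and so}\qquad\norm{u_x}_{L^\infty}\asymp\la^{-\gamma}.
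\end{equation}
The gradient is unbounded, so $\la\to0$ as $t\to T_*$. Consequently
\begin{equation}\label{eq:law}
\la(t)^\delta=\delta\int_t^{T_*}a\,dt'\asymp T_*-t .
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}
\begin{enumerate}[label=(\roman*)]
\item \textbf{(Time and location).} Take $t=0$ in \eqref{eq:law}, and use $|\dot\xi|\le\norm{u_0}_{L^\infty}$.

\item \textbf{(A single singular point).} By \eqref{eq:Qb} and \eqref{eq:B3}, the derivatives of $W$ of orders $1$ to $5$ are bounded on $|x|\ge\epsilon$, uniformly in time, for each $\epsilon>0$. Moreover $u$ is bounded and $\xi(t)\to x_*$.

\item \textbf{(The rate).} Combine \eqref{eq:grad}, \eqref{eq:law} and the definition of $\la$.

\item \textbf{(Convergence to $Q$).} For $|y|\le1/\la$ and $j\le5$, \eqref{eq:rough} gives
\[
\big|\partial_y^j\big(\la^{-\sigma}W(\la y,t)-Q(y)\big)\big|\lesssim\la^{p-\sigma}\jb y^{p-j}.
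\]

\item \textbf{(Convergence to $S$).} Since $\delta<\gamma$, we have $\la/\rho\to0$. For bounded $y$,
\[
\rho^{-\sigma}W(\rho y,t)=Q_{\la/\rho}(y)+O(\rho^{p-\sigma}).
\]
By Proposition \ref{prop:Q}, $Q_\epsilon\to S$ locally uniformly as $\epsilon\to0$.

\item \textbf{(H\"older bounds and the cusp).} By \eqref{eq:grad}, $|W_x|\lesssim|x|^{\sigma-1}+1$. Since $u$ is bounded, it is bounded in $C^\sigma$. The upper bound $[u]_{C^{0,s}}\lesssim\la^{\sigma-s}$ follows by interpolation with \eqref{eq:grad}, and the lower bound follows from the estimate in (iv). The constants here may depend on $\norm{u_0}_{L^\infty}$.

The derivative $u_t$ is bounded in $H^{-1}$, so $u(\cdot,t)$ has a limit in $H^{-1}$. By equicontinuity the convergence is locally uniform, and $\kappa(t)\to u(x_*,T_*)$. Finally, let $t\to T_*$ in the bound $|W-Q_\la|\le Mr^p$, valid for $|x|\le1$.\qed
\end{enumerate}

\subsection{Proof of Corollary \ref{cor:open}}
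Take $P_\gamma^\la$ and $N$ from Lemma \ref{lem:corr}, and let $\Pi_\la=P_\gamma^\la+(N-1)\la^\gamma\psi_\la$. Then
\[
\Pi_\la'(0)=0,\qquad\LL\Pi_\la\asymp\psi_\la,\qquad\norm{\Pi_\la}_{5,\beta+\gamma}\lesssim1 .
\]
For $0<\la_0\le1$ define
\[
u_0=-\chi(x/2)\,(Q_{\la_0}+\Pi_{\la_0})\in C_c^\infty(\R).
\]
This datum has $\kappa(0)=0$ and $\la(0)=\la_0$. On $[-2,2]$ we have $\Wt=\Pi_{\la_0}$, and elsewhere the derivatives of $\Wt$ are bounded. Since $\beta+\gamma>p$, condition \eqref{eq:D1} holds uniformly in $\la_0$.

The odd function $f=w-\Pi_{\la_0}$ vanishes on $[-1,1]$, and $\norm f_{1,\beta+\gamma}\lesssim1$. So $|\LL f|\lesssim x$ for $x\le1/2$, by \eqref{eq:odd}. For $x\ge1/2$, Lemma \ref{lem:calc} gives $|\LL f|\lesssim x^\beta\lesssim x$. Thus \eqref{eq:D1} and \eqref{eq:D2} both hold with a constant $A_0$ independent of $\la_0$.

Fix $\la_0$ strictly below the threshold $\la_*$ for $A=2A_0$, and perturb $u_0$ by $o(1)$ in $H^6\subset C^5$. Then $\la_0$, $r$ and $\psi_{\la_0}$ change by factors $1+o(1)$, uniformly in $x$. The derivatives in \eqref{eq:D1} change by $o(1)$ in $L^\infty$. By Lemma \ref{lem:calc}, $Y$ changes by $o(1)x$. Hence Theorem \ref{thm:main} applies with $A=2A_0$ on a neighborhood of $u_0$.\qed

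\subsection{The Range of $\alpha$}
The lower bound $\alpha\ge3/10$ is used only to ensure $\beta<2\gamma-1$, so that $p$ exists. We do not claim that it is the true threshold for this regime. We also do not prove that the singularity is the only stable one for $\alpha\ge1/3$, or that $Q$ is unique up to symmetries.

\appendix
\section{Toolbox}
\subsection{The Fractional Laplacian on Odd Functions}\label{app:odd}
For odd $f$ and $x>0$, formula \eqref{eq:sing} becomes
\begin{equation}\label{eq:odd}
\Lambda f(x)=\int_0^\infty(f(x)-f(y))\KK(x,y)\,dy+k(0)x^{-\gamma}f(x),\qquad
\KK=\frac{C_\alpha}{|x-y|^{1+\gamma}}-\frac{C_\alpha}{(x+y)^{1+\gamma}}>0,
\end{equation}
with $k(0)=2C_\alpha/\gamma$. The integral converges and is continuous in $x$ whenever $f$ is locally Lipschitz on $(0,\infty)$ and bounded by a sum of powers $x^q$ with $-2<q<1+\gamma$. We take \eqref{eq:odd} as the definition for such $f$. It corresponds to truncating \eqref{eq:sing} symmetrically, so $\Lambda x=0$.

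Positivity of $\KK$ gives the \emph{touching principle}:
\begin{equation}\label{eq:touch}
f\le g\text{ on }(0,\infty),\quad f(x_0)=g(x_0)\quad\Longrightarrow\quad\Lambda f(x_0)\ge\Lambda g(x_0).
\end{equation}

Let $J(x,y)=\KK(x,y)/x$, extended continuously to $x=0$. The binomial series gives
\[
\KK(x,y)=\sum_{n\text{ odd}}b_n\min\{x,y\}^n\max\{x,y\}^{-1-\gamma-n},\qquad b_n>0 .
\]
It follows that
\begin{equation}\label{eq:J}
x\mapsto J(x,y)\quad\text{increases on }[0,y)\text{ and decreases on }(y,\infty).
\end{equation}
If in addition $f$ is $C^3$ near $0$ and $f'(0)=0$, we may divide \eqref{eq:odd} by $x$ and let $x\to0$. This gives
\begin{equation}\label{eq:zero}
(\Lambda f)'(0)=-\int_0^\infty f(y)J(0,y)\,dy .
\end{equation}
Appendix \ref{app:Q} uses no other part of this toolbox.

\subsection{Lemmas}
Below, the triple $(\MM,h,q_0)$ is either $(\LL,\psi,\beta)$ or $(\GG,Q,\sigma)$.

\begin{lemma}[Comparison]\label{lem:comp}
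Let $f$ be continuous on $\R\times[0,t_1]$, odd in $x$, of at most linear growth, and $C^1$ for $x,t>0$. Suppose $(\partial_t-\MM)f\ge0$. Suppose also that $f\ge0$ at $t=0$, and for all large $x$ uniformly in $t$. Then $f\ge0$.
\end{lemma}

\begin{proof}
Take $b>\sup_{x,t}Q_\la'$. At a negative minimum of $e^{-bt}f$ on $x\ge0$ we would have $f_t\le bf$, $f_x=0$ and $\Lambda f\le0$. This gives $(\partial_t-\MM)f<0$.
\end{proof}

\begin{lemma}[Weighted calculus]\label{lem:calc}
Uniformly in $\la$,
\[
\norm{fg}_{n,q+q'}\lesssim\norm f_{n,q}\norm g_{n,q'},\qquad
\norm f_{i,q}\lesssim\norm f_{0,q}^{1-i/n}\norm f_{n,q}^{i/n}\quad(i\le n).
\]
If $-1<q<\gamma$, or if $f$ is odd and $-1<q<1+\gamma$, then
\[
\norm{\Lambda f}_{n,q-\gamma}+\norm{\MM f}_{n,q-\gamma}\lesssim\norm f_{n+1,q}.
\]
\end{lemma}

\begin{proof}
The first bound is Leibniz's rule. The second is the usual interpolation inequality on intervals of length comparable to $r$.

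For the third, let $\norm f_{n+1,q}=1$ and $j\le n$. Freeze $r$ at the point considered, and split the kernel as in Lemma \ref{lem:top}, with $\ell=r/4$. By the mean value theorem, the near part contributes $O(r^{q-j-\gamma})$ to $\partial_x^j\Lambda f$. The far part is $c_0\ell^{-\gamma}f^{(j)}-\omega^{(j)}*f$, and
\[
|\omega^{(j)}*f|\lesssim\int\frac{(\la^2+y^2)^{q/2}}{(r+|y|)^{1+\gamma+j}}\,dy\lesssim r^{q-j-\gamma}\qquad(-1<q<\gamma+j).
\]
If $j=0$ and $f$ is odd, we use instead $|\omega(x-y)-\omega(x+y)|\lesssim r(r+|y|)^{-2-\gamma}$. The bound on $\MM f$ then follows from \eqref{eq:Qb}.
\end{proof}

\begin{lemma}[Two-point principle]\label{lem:two}
Let $\la=1$ and $R\ge0$. Let $g$ be odd, with $\norm g_{3,q}<\infty$ for some $q\in(q_0,1+\gamma)$. Suppose that $\phi=g/h$ is strictly increasing on $[0,R]$ and nondecreasing near infinity, and that $\MM g/x$ is strictly decreasing on $[R,\infty)$. Then $\phi$ is nondecreasing on $[0,\infty)$.
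\end{lemma}

\begin{proof}
Otherwise $\phi(x_1)-\phi(x_2)$ attains a maximum $D>0$ over $0\le x_1\le x_2$. At this pair, $x_1$ maximizes $\phi$ on $[0,x_2]$, so $x_1\ge R$. Also $\phi'(x_1)=\phi'(x_2)=0$, since $\phi$ is even and $C^1$.

The function $g-\phi(x_i)h$ vanishes at $x_i$ together with its derivative, and $\MM h=0$. By \eqref{eq:odd}, or by \eqref{eq:zero} if $x_i=0$,
\[
\frac{\MM g}x(x_i)=\int_0^\infty(\phi(y)-\phi(x_i))\,h(y)J(x_i,y)\,dy .
\]
Put $\Phi(y)=\max_{[0,y]}\phi-\phi(x_1)$. By the definition of $D$,
\[
\phi-\phi(x_1)\le\Phi\le\phi-\phi(x_2).
\]
Moreover $\Phi\le0$ on $[0,x_1]$, $\Phi=0$ on $[x_1,x_2]$, and $\Phi\ge0$ on $[x_2,\infty)$. Hence \eqref{eq:J} gives
\[
\frac{\MM g}x(x_1)\le\int_0^\infty\Phi h\,J(x_1,y)\,dy\le\int_0^\infty\Phi h\,J(x_2,y)\,dy\le\frac{\MM g}x(x_2).
\]
This contradicts the strict decrease of $\MM g/x$.
\end{proof}

For $q_0<q<1+\gamma$ put $h_q=h\jb x^{q-q_0}$. When $\la=1$, there is $C_q>0$ such that
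\begin{equation}\label{eq:asym}
\MM h_q\sim C_qx^{q-\gamma},\qquad(\MM h_q/x)'\sim-C_q(1+\gamma-q)x^{q-\gamma-2}\qquad(x\to\infty).
\end{equation}
Indeed, as $\epsilon\to0$, Proposition \ref{prop:Q} shows that $Q_\epsilon\to S$ and $\epsilon^qh_q(x/\epsilon)\to c'x^q$ in $C^\infty_{\rm loc}(0,\infty)$, with $c'>0$. The latter functions are bounded by $C\jb x^q$. We may thus pass to the limit in the rescaled operator, in $C^1$ near $x=1$. This gives \eqref{eq:asym} with $C_q=c'm(q)$ for $\LL$, and $C_q=c'(c_*q-k(q))$ for $\GG$. Both are positive by Lemma \ref{lem:k}.

\begin{lemma}[Elliptic estimate]\label{lem:ell}
Let $q_0<q<1+\gamma$, and let $f$ be odd with $\norm f_{4,q}<\infty$. Then
\[
\norm f_{0,q}\lesssim\norm{\MM f}_{3,q-\gamma}+\la^{1-q}|f'(0)|.
\]
\end{lemma}

\begin{proof}
By scaling and linearity we may assume $\la=1$ and $\norm{\MM f}_{3,q-\gamma}\le1$. Since $\MM f$ is odd,
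\[
|(\MM f/x)'|\lesssim x\jb x^{q-\gamma-3}.
\]
Fix $q_1\in(\max\{q,1\},1+\gamma)$. By \eqref{eq:asym} there is $R\ge1$ such that $-(\MM h_s/x)'\gtrsim x^{s-\gamma-2}$ on $[R,\infty)$, for $s=q$ and $s=q_1$.

The function $\MM x/x$ equals $Q/x+Q'$ or $Q/x$. We have $(Q/x)'=x^{-2}\int_0^xyQ''\,dy$. So by Proposition \ref{prop:Q}(a), $\MM x/x$ is nonincreasing, and $-(\MM x/x)'\gtrsim x$ on $[0,R]$.

Let $g=Bh_{q_1}+B'x\pm f$. Choose $B$ large and then $B'$ large, both independent of $f$. Then $\MM g/x$ is strictly decreasing on $[0,\infty)$. Since $q_1>\max\{q,1\}$, the ratio $g/h$ increases near infinity. Lemma \ref{lem:two}, with $0$ in place of $R$, gives
\[
|(f/h)'|\le\big(B\jb x^{q_1-q_0}+B'x/h\big)'\lesssim x\qquad\text{on }[0,R].
\]

Next let $g=B''h_q+\epsilon h_{q_1}\pm f$ with $\epsilon>0$. For large $B''$, independent of $f$ and $\epsilon$, the ratio $g/h$ is strictly increasing on $[0,R]$, and $\MM g/x$ is strictly decreasing on $[R,\infty)$. Again $g/h$ increases near infinity. Apply Lemma \ref{lem:two} and let $\epsilon\to0$. We get $|(f/h)'|\le B''(\jb x^{q-q_0})'$ on $[0,\infty)$. Integration from $0$ finishes the proof.
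\end{proof}

\begin{lemma}[Correctors]\label{lem:corr}
Let $0<s\le\gamma$ and $G=\psi/(1+x\psi)$. There is $N>0$ such that
\[
P_s^\la=r^s\psi_\la-N\la^{\beta+s}G(x/\la)
\]
satisfies, uniformly in $\la$,
\[
\LL P_s^\la\asymp r^{s-\gamma}\psi_\la,\qquad\norm{P_s^\la}_{5,\beta+s}\lesssim1,\qquad
|P_s^\la|\lesssim r^s\psi_\la,\qquad|\la\partial_\la P_s^\la|\lesssim(\la/r)^\delta r^s\psi_\la .
\]
\end{lemma}

\begin{proof}
The function $G$ is smooth and odd, with $|G^{(j)}|\lesssim\jb x^{-1-j}$. Together with \eqref{eq:Qb}, this gives the last three bounds. Lemma \ref{lem:calc} then gives the upper bound on $\LL P_s^\la$.

For the lower bound take $\la=1$. By concavity of $Q$ and Lemma \ref{lem:k},
\[
\LL(1/x)=(Q/x)'-k(-1)x^{-1-\gamma}<0 .
\]
We have $G=\min_{0<\tau<1}\big[(1-\tau)^2\psi+\tau^2/x\big]$, and the minimum is attained at each $x>0$. So \eqref{eq:touch} gives $\LL G<0$ on $(0,\infty)$. Applying \eqref{eq:zero} to $G-\psi<0$ gives $(\LL G)'(0)<0$. Thus $-\LL G\gtrsim x$ on bounded intervals.

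By \eqref{eq:asym}, $\LL(\psi\jb x^s)\gtrsim x^{\beta+s-\gamma}$ for large $x$, and this function is $O(x)$ on bounded intervals. Any large $N$ works.
\end{proof}

\section{Derivation and Properties of the Steady Profile}\label{app:Q}
\begin{lemma}\label{lem:k}
We have $k(\sigma)>0$ and $k(-1)>0$, and $c_*q>k(q)$ for $\sigma<q<1+\gamma$. There is $\beta\in(0,\sigma)$ such that $m<0$ on $[-\sigma,\beta)$ and $m>0$ on $(\beta,1+\gamma)$. Moreover $\beta<2\gamma-1$.
\end{lemma}

\begin{proof}
By \eqref{eq:odd}, $k(q)=k(0)+\int_0^\infty(1-y^q)\KK(1,y)\,dy$. So $k$ is strictly concave. The substitution $y\mapsto1/y$ changes the sign of $\int_0^\infty(y^q-y^{-\sigma-q})\KK(1,y)\,dy$, so $k(q)=k(-\sigma-q)$. Hence $k$ is strictly decreasing for $q\ge0$. Since $k(1)=0$, we get $k(\sigma)>0$ and $k(-1)=k(\gamma)>0$. The function $c_*q-k(q)$ increases for $q\ge0$ and vanishes at $\sigma$.

The function $m$ is convex, and
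\[
m(-\sigma)=-k(0)<0,\qquad m(0)=k(\sigma)-k(0)<0,\qquad m(\sigma)=k(\sigma)>0 .
\]
This gives $\beta$ and the stated signs.

Finally let $q=2\gamma-1=1-2\sigma$. If $q\ge\sigma$, then $\beta<q$. Otherwise $0<q<\sigma$, and concavity with $k(1)=0$ gives $k(\sigma)\ge\frac\gamma{2\sigma}k(q)$. Therefore
\[
m(q)=\frac\gamma\sigma k(\sigma)-k(q)\ge\Big(\frac{\gamma^2}{2\sigma^2}-1\Big)k(q)>0,
\]
because $\gamma/\sigma\ge3/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Q}]
Write $\NN(v)=vv'-\Lambda v$ and $v_\la=\la^\sigma v(\cdot/\la)$. A \emph{subsolution} is an odd function, locally Lipschitz on $(0,\infty)$, with $\NN(v)\ge0$ almost everywhere there. Dilation preserves subsolutions. By \eqref{eq:touch}, so does taking the maximum of two.

\emph{Step 1: barriers.} Let $\underline v=S-x^\beta$. Since $m(\beta)=0$, we have $\NN(\underline v)=\beta x^{2\beta-1}>0$. So $\underline v_+=\max\{\underline v,0\}$ is a subsolution.

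For large $B$ let $g=x^\beta-Bx^{\beta-\delta}$, $v^\sharp=S-g$ and $x_B=(2B)^{1/\delta}$. For $x\ge x_B$ we have $|gg'|\le x^{2\beta-1}$. Since $m(\beta-\delta)<0$,
\[
\NN(v^\sharp)=Bm(\beta-\delta)x^{2\beta-1}+gg'\le0\qquad(x\ge x_B).
\]
The ratio $v^\sharp/x^\sigma$ decreases until $x_B$ and increases afterwards. Its minimum is $c_B=c_*-1/(4B)>0$. Define $\bar v=c_Bx^\sigma$ for $x\le x_B$, and $\bar v=v^\sharp$ for $x\ge x_B$.

Then $\bar v$ is $C^1$ on $(0,\infty)$, the ratio $\bar v/x^\sigma$ is nondecreasing, and $\underline v_+\le\bar v\le\min\{S,v^\sharp\}$. The function $\bar v$ is concave, because $x^{2-\sigma}\bar v''=-c_*\sigma\gamma+O(1/B)$. At $x_0\ge x_B$ it is touched from above by $v^\sharp$. At $x_0<x_B$ it is touched from above by $v^\sharp_{x_0/x_B}$. Hence $\NN(\bar v)\le0$ on $(0,\infty)$.

\emph{Step 2: concave envelopes.} Let $\mathcal S$ be the set of subsolutions $v$ with $\underline v_+\le v\le\bar v$. We claim that the least concave majorant $\hat v$ on $[0,\infty)$ of any $v\in\mathcal S$ belongs to $\mathcal S$. For local equations this device is due to Alvarez, Lasry and Lions \cite{ALL}.

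Clearly $v\le\hat v\le\bar v$. So $\hat v(0)=0$ and $\hat v$ is sublinear, and $\hat v(x)=\int_0^\infty\min\{x,b\}\,d\varpi(b)$ with $\varpi=-\hat v''\ge0$. A direct computation of $\Lambda\min\{x,b\}$ gives
\begin{equation}\label{eq:conc}
\Lambda\hat v(x)=\frac{C_\alpha}{\gamma\sigma}\int_0^\infty\big((x+b)^\sigma-|x-b|^\sigma\big)\,d\varpi(b).
\end{equation}
By \eqref{eq:touch}, $\NN(\hat v)\ge0$ almost everywhere on $\{\hat v=v\}$.

Let $(x_1,x_2)$ be a component of $\{\hat v>v\}$. There $\hat v$ is affine, with some slope $s$. The component is bounded, since $\hat v$ is unbounded and sublinear. The integrand in \eqref{eq:conc} is convex in $x$ on either side of $b$, and $\varpi$ has no mass in $(x_1,x_2)$. So $s\hat v-\Lambda\hat v$ is concave on the component, and it suffices to check its sign at the endpoints.

If $x_1=0$, then $\hat v$ is linear near $0$ and this function tends to $0$. If $x_i>0$, then for $\epsilon>0$
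\[
\int_{x_i}^{x_i+\epsilon}\Lambda v\,dx\le\tfrac12v(x_i+\epsilon)^2-\tfrac12v(x_i)^2\le\tfrac12(\hat v(x_i)+s\epsilon)^2-\tfrac12\hat v(x_i)^2 .
\]
Divide by $\epsilon$ and let $\epsilon\to0$. We obtain $s\hat v(x_i)\ge\Lambda v(x_i)\ge\Lambda\hat v(x_i)$, which proves the claim.

\emph{Step 3: Perron's method.} Let $Q$ be the pointwise supremum of $\mathcal S$. By Step 2, there is an increasing sequence of concave members of $\mathcal S$ that converges to $Q$ at every positive rational. Its limit is continuous and dominates every member, so it equals $Q$. The sequence is locally uniformly Lipschitz and bounded by $S$. We may therefore pass to the limit in $(v^2/2)'\ge\Lambda v$. Thus $Q\in\mathcal S$, and $Q$ is concave. Being nonnegative and unbounded, it is positive and increasing on $(0,\infty)$.

Suppose $\NN(Q)(x_0)>0$ at a point of differentiability. Then $Q(x_0)<\bar v(x_0)$, by \eqref{eq:touch}. The one-sided derivatives of the concave function $Q$ are continuous at $x_0$, so $\NN(Q)$ has a positive lower bound near $x_0$. Add to $Q$ a small nonnegative smooth bump supported there. Off its support, the bump only increases $\NN$. We obtain a larger member of $\mathcal S$, which is impossible.

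Hence $QQ'=\Lambda Q$ almost everywhere. On local H\"older--Zygmund spaces $\Lambda$ loses only $\gamma<1$ derivatives. Iterating the equation gives $Q\in C^\infty(0,\infty)$.

For $\la>1$ we have $Q_\la\le\bar v_\la\le\bar v$. So $\max\{Q,Q_\la\}\in\mathcal S$, and $Q_\la\le Q$. This means that $Q/x^\sigma$ is nondecreasing, that is, $\psi\ge0$.

\emph{Step 4: regularity at the origin.} Let $b_0=\lim_{x\to0}Q/x^\sigma\in[0,c_B]$. As $\la\to\infty$, the concave solutions $Q_\la$ converge to $b_0x^\sigma$, which must then be a solution. This forces $b_0\in\{0,c_*\}$, so $b_0=0$.

Apply \eqref{eq:conc} to $Q$ and keep only $b\le x$. This gives
\[
\frac{Q^2}x\ge QQ'=\Lambda Q\gtrsim x^{-\gamma}\int_0^xb\,d\varpi(b)=x^{-\gamma}(Q-xQ').
\]
Thus $(x/Q)'\lesssim x^{\gamma-1}$. If $Q'(0+)$ were infinite, integration would give $x/Q\lesssim x^\gamma$, contradicting $b_0=0$. So $Q$ is Lipschitz on $\R$.

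Let $f=\chi Q$ and $F=\Lambda f-ff'$. Near $0$ we have $F=-\Lambda((1-\chi)Q)$. So $F$ is smooth on $\R$, and by its decay it lies in every $H^s$. Let $\Delta_j$, $j\ge0$, be the annular Littlewood--Paley blocks. Apply $\Delta_j$ to the definition of $F$ and test against $\Delta_jf$:
\[
2^{j\gamma}\norm{\Delta_jf}_{L^2}\lesssim\norm{f'}_{L^\infty}\norm{\Delta_jf}_{L^2}+\norm{[\Delta_j,f]f'}_{L^2}+\norm{\Delta_jF}_{L^2}.
\]
For $s>0$, the commutator estimate \cite[Lemma 2.100]{BCD} states that
\[
\sum_j4^{js}\norm{[\Delta_j,f]f'}_{L^2}^2\le C_s\norm{f'}_{L^\infty}^2\norm f_{H^s}^2 .
\]
So $f\in H^s$ implies $f\in H^{s+\gamma}$. Starting from $s=1$, we conclude that $Q\in C^\infty(\R)$.

Concavity gives $Q'(0)>0\ge Q'''(0)$. Three derivatives of the equation give $4Q'(0)Q'''(0)=(\Lambda Q'')'(0)$. If $Q'''(0)=0$, the right side is positive by \eqref{eq:zero}, a contradiction. This proves (a).

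\emph{Step 5: behavior at infinity.} Let $R=Q-\underline v$. Then $0\le R\le Bx^{\beta-\delta}$. For $\ell\ge1$, the function $R^\ell(x)=\ell^{\delta-\beta}R(\ell x)$ obeys the same bounds and solves
\[
Q_{1/\ell}\,(R^\ell)'=\Lambda R^\ell-(\underline v_{1/\ell})'R^\ell-\beta x^{2\beta-1}.
\]
Since $Q\le Q_{1/\ell}\le S$, the iteration of Step 3 bounds $Q_{1/\ell}$ and its reciprocal in $C^\infty_{\rm loc}(0,\infty)$, uniformly in $\ell$. The same iteration then applies to $R^\ell$. It starts from the pointwise bound and gains $1-\gamma$ derivatives at each step. Evaluating the resulting bounds at $x=1$ gives (b).

In particular $\psi=\delta x^\beta+O(x^{\beta-\delta})$ at infinity. We have $\psi\ge0$ and $\LL\psi=0$ with $\la=1$. At a zero $x_0>0$ of $\psi$, formula \eqref{eq:odd} would give $\LL\psi(x_0)>0$. So $\psi>0$ on $(0,\infty)$. Finally $\psi'(0)=\gamma Q'(0)>0$, which proves (c).
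\end{proof}

\section{Evolution Equations for Derivatives and Localized Errors}\label{app:evol}
From \eqref{eq:fb} and $\dot\xi=\kappa$ we get $W_t=WW_x-\Lambda W+\dot\kappa$. Hence
\[
\Wt_t=\LL\Wt+\Wt\Wt_x-a\psi_\la+\dot\kappa .
\]
For $j\ge1$, the derivative $g=\partial_x^j\Wt$ satisfies
\begin{equation}\label{eq:dj}
g_t=Wg_x-\Lambda g+\sum_{i=0}^j\binom{j+1}i\partial_x^{j+1-i}Q_\la\,\partial_x^i\Wt
+\sum_{i=1}^j\binom ji\partial_x^i\Wt\,\partial_x^{j+1-i}\Wt-a\,\partial_x^j\psi_\la .
\end{equation}
Put $d=(\LL w)(0,t)=\partial_xz_1(0,t)$. The localized error solves
\[
w_t=\LL w-a\psi_\la-d+E,
\]
where $E(0,t)=0$ and
\begin{equation}\label{eq:E}
E_x=\chi\,(\Wt\Wt_x)_x+\chi\,\big(\LL(\Wt-w)\big)_x+(1-\chi)\,(a\psi_\la-\LL w)_x .
\end{equation}
Let $H=\int_0^xE_e\,dy$. The odd part of the equation for $w$, and the integral of its even part, read
\[
\partial_tw_o=Y-a\psi_\la+E_o,\qquad z_t=z_1-x\,d+H .
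\]
Apply $\LL$ to the first equation, and $\GG$ once and then twice to the second. By \eqref{eq:ker} and $\partial_tQ_\la=a\psi_\la$,
\begin{align}
Y_t&=\LL Y+F_Y,&F_Y&=\LL E_o+a(\psi_\la w_o)_x,\label{eq:Y}\\
\partial_tz_1&=Z-d\,Q_\la+F_1,&F_1&=\GG H+a\psi_\la z_x,\\
Z_t&=\GG Z+F_Z,&F_Z&=\GG F_1+a\psi_\la\partial_xz_1 .
\end{align}
Finally, differentiate the equations for $w_o$ and $z_1$ at $x=0$, and use $w_x(0,t)=0$:
\begin{equation}\label{eq:mod}
a\,\psi_\la'(0)=Y_x(0,t)+E_x(0,t),\qquad
\dot d+Q'(0)\la^{-\gamma}d=Z_x(0,t)+\partial_xF_1(0,t).
\end{equation}

\end{document}
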